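\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\et}{\textrm{\'et}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\Brbig}{\mathrm{Br}^{\mathrm{big}}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\fib}{fib}

\newtheorem{theorem}{Theorem}[section]
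\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Invertibility in Twisted Parametrized Stable Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every tensor-invertible presentable stable $\infty$-category is equivalent to the category of spectra. The hypothesis of local freeness can therefore be dropped from Douglas's classification of bundles of categories of spectra: all invertible local systems of stable categories on a space $X$ are classified by maps $X\to B\Pic(S^0)$. More generally, we show that over any connective commutative ring spectrum every invertible linear category is the category of modules over an Azumaya algebra. This was previously known for truncated rings. We obtain the same conclusion over ring spectra with even, regular Noetherian homotopy, such as complex $K$-theory, and we prove that invertible modules over sheaves of spectra on a locally compact Hausdorff space are locally free.
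\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

In order to describe Floer homotopy types of nontrivially polarized manifolds, Douglas~\cite{douglas} developed a theory of line bundles in which the role of the ground ring is played by the category $\Sp$ of spectra. He called these bundles \emph{haunts}, and their sections \emph{specters} or twisted parametrized spectra. His basic classification theorem says that haunts on a space $X$ correspond to maps $X\to B\Pic(S^0)$. Ando, Blumberg, and Gepner~\cite[Appendix A]{abg} related haunts to the Brauer space of the sphere spectrum, and Hedenlund and Moulinos~\cite{hm} have given a full $\infty$-categorical account of the classification.

In algebraic geometry a line bundle may be defined either as a locally free module of rank one or as a module that is invertible under the tensor product. Haunts are defined by the first condition. To know that the second gives nothing more, one must show that if $\CC$ and $\DD$ are presentable stable categories with $\CC\otimes\DD\simeq\Sp$, then $\CC\simeq\Sp$. Antieau and Gepner~\cite{ag} proved this under the assumption that $\CC$ is compactly generated. Whether that assumption is automatic, over the sphere or over another ring, is the question of whether the two categorical Brauer groups introduced by To\"en~\cite[\S2]{toen} agree. The strongest earlier result we know is due to Stefanich~\cite{stefanich}, who showed that they agree over connective ring spectra with finitely many nonzero homotopy groups; he reports that the Noetherian case of this was also found by Antieau and Ramzi. One cannot simply pass to the limit up the Postnikov tower of the sphere, because nonzero spectra such as $K/p$ vanish after base change to every stage of that tower.

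We remove the truncation hypothesis. Over every connective commutative ring spectrum, invertible categories are compactly generated. In particular, \emph{the only invertible presentable stable category is $\Sp$}, and Douglas's classification holds for all invertible local systems, with no assumption on their fibres. A separate argument handles ring spectra with even regular homotopy, so that our results cover each of the coefficient rings $S^0$, $H\Z$, $MU$, and $K$ considered in~\cite{douglas}. We do not settle the question for arbitrary nonconnective ring spectra.

\subsection{Overview}

Section~\ref{sec:invertible} states the main theorem, derives the classification of invertible local systems from it, and collects the facts we need about compact morphisms.

Section~\ref{sec:connectivity} contains the principal idea. An invertible category over a connective ring has no evident $t$-structure, but we show that its objects have a connectivity $\nu$ that is well defined up to a bounded error. Each extension may lower $\nu$ by a constant. By repeated bisection, an extension of $m$ objects therefore lowers it by only about $\log m$. The layers of a Postnikov tower gain connectivity linearly, which more than pays for this loss, and so such towers converge. In section~\ref{sec:connective} we apply this to the tower of trivializations provided by the theorems of Stefanich and Antieau--Gepner, and show that its limit is a trivialization.

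Section~\ref{sec:periodic} treats periodic coefficients. There we produce compact objects from eigenvectors of compact endomorphisms. In section~\ref{sec:sheaves} we replace parametrized spectra by arbitrary sheaves of spectra and show that invertible modules are again locally free.

\section{Invertible Linear Categories} \label{sec:invertible}

An invertible module over an ordinary ring is finitely generated for a simple reason: the element $1$ is a finite sum $\sum\phi_i(x_i)$, and the $x_i$ generate. For an invertible category, the unit is still assembled from finitely many values of the pairing with the inverse, but it is no longer clear that the objects being paired can be chosen compact. What we do have is a supply of compact \emph{morphisms}. We first state our results and then review this notion.

\subsection{The Classification}

Throughout, ``category'' means $\infty$-category and $R$ is an $E_\infty$ ring spectrum. An \emph{$R$-linear category} is a module over $\Mod_R$ in presentable categories. These form a symmetric monoidal category $\Cat_R$, and $\Cat_{S^0}$ consists of all presentable stable categories. Unadorned tensor products are taken over $R$. We write $\Brbig(R)$ for the space of invertible objects of $\Cat_R$, and $\Br(R)$ for the union of those components that consist of compactly generated categories. The component of the unit is $B\Pic(R)$, since the $R$-linear endofunctors of $\Mod_R$ are the $R$-modules.

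We rely on the following two theorems.

\begin{theorem}[Antieau--Gepner {\cite[\S3 and Corollary 7.13]{ag}}] \label{thm:ag}
A compactly generated $R$-linear category is invertible if and only if it is the category of modules over an Azumaya $R$-algebra. If $R$ is connective, then \'etale descent gives
\begin{align*}
\pi_0\Br(R)&\cong H^1_{\et}(\pi_0R;\Z)\times H^2_{\et}(\pi_0R;\mathbb{G}_m),\\
\pi_0\Pic(R)&\cong H^0_{\et}(\pi_0R;\Z)\times H^1_{\et}(\pi_0R;\mathbb{G}_m).
\end{align*}
A map of connective ring spectra that is bijective on $\pi_0$ induces isomorphisms on both groups. The first group vanishes when $\pi_0R=\Z$.
\end{theorem}

\begin{theorem}[Stefanich {\cite[Introduction and \S5.6]{stefanich}}] \label{thm:stefanich}
If $R$ is connective and has finitely many nonzero homotopy groups, then $\Brbig(R)=\Br(R)$.
\end{theorem}

Call $R$ \emph{even regular} if $\pi_*R$ is Noetherian and concentrated in even degrees, and each of its graded localizations at a homogeneous prime has maximal homogeneous ideal generated by a homogeneous regular sequence. Complex $K$-theory and the Lubin--Tate theories are examples. Our main result is the following.

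\begin{theorem} \label{thm:main}
Suppose that $R$ is either
\begin{enumerate}
\item[(a)] connective, or
\item[(b)] even regular.
\end{enumerate}
Then every invertible $R$-linear category is compactly generated, and so is the category of modules over an Azumaya $R$-algebra. That is, $\Brbig(R)=\Br(R)$.
\end{theorem}

Part (a) is proved in section~\ref{sec:connective} and part (b) in section~\ref{sec:periodic}. Combining (a) with theorem~\ref{thm:ag} gives:

\begin{cor} \label{cor:sphere}
If $\CC$ and $\DD$ are presentable stable categories with $\CC\otimes\DD\simeq\Sp$, then $\CC\simeq\Sp$. Consequently $\Brbig(S^0)\simeq B\Pic(S^0)$.
\end{cor}

A local system of $R$-linear categories on a space $X$ is a functor from the homotopy type of $X$ to $\Cat_R$. Local systems are tensored pointwise, and the unit is the system of parametrized $R$-modules. An \emph{$R$-haunt} is a local system all of whose fibres are equivalent to $\Mod_R$.

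\begin{cor} \label{cor:haunts}
For $R$ as in theorem~\ref{thm:main}, the space of invertible local systems of $R$-linear categories on $X$ is $\Map(X,\Br(R))$. If $R$ is connective and $X$ is nonempty, then every such system is an $R$-haunt if and only if
\[
H^1_{\et}(\pi_0R;\Z)=H^2_{\et}(\pi_0R;\mathbb{G}_m)=0 .
\]
In particular, for $R=S^0$, $H\Z$, or $MU$, the space of all invertible local systems is $\Map(X,B\Pic(R))$.
\end{cor}

\begin{proof}
A local system is invertible exactly when its fibres are, so the invertible systems form the space $\Map(X,\Brbig(R))$. The $R$-haunts are the maps that land in the unit component. Now apply theorems~\ref{thm:main} and~\ref{thm:ag}.
\end{proof}

\subsection{Compact Morphisms} \label{sec:compact}

We recall some of the theory of dualizable categories from~\cite[\S D.7]{sag}, \cite{efimov}, and~\cite{ramzi}. A presentable stable category $\CC$ is dualizable in $\Cat_{S^0}$ if and only if the colimit functor $\Ind(\CC)\to\CC$ has a left adjoint $\hat Y$. This adjoint is fully faithful and comes with a natural map $\hat Y\to Y$ to the Yoneda embedding. A morphism $h:x\to y$ is \emph{compact} if, for every map from $y$ to a filtered colimit $\colim z_i$, the composite with $h$ factors through some $z_i$. Equivalently, $Y(h)$ factors through $\hat Y(y)$. In a dualizable category the following hold.

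\begin{enumerate}
\item[(C1)] Compact morphisms form a two-sided ideal, closed under shifts and finite direct sums. They are preserved by any functor that has a colimit-preserving right adjoint. In a compactly generated category they are the morphisms that factor through a compact object.
\item[(C2)] If $(y_i)$ is a filtered system representing $\hat Y(y)$, then $y=\colim y_i$, each $y_i\to y$ is compact, and for each $i$ some transition map $y_i\to y_j$ is compact.
\item[(C3)] Every compact morphism is a composite of two compact morphisms.
\item[(C4)] If a localizing subcategory $\mathcal{A}\subset\CC$ is generated by compact objects of $\CC$, and $\CC/\mathcal{A}$ is compactly generated, then $\CC$ is compactly generated~\cite[\S6]{efimov}.
\end{enumerate}

Now let $\OO$ be a rigid symmetric monoidal category. We will use $\OO=\Mod_R$ and, in section~\ref{sec:sheaves}, sheaves of spectra on a compact Hausdorff space. Let $\CC$ be an invertible $\OO$-module with inverse $\DD$. Write $\psi\boxtimes y$ for the image of $(\psi,y)$ in $\DD\otimes_\OO\CC$, and $\pair{\psi}{y}$ for its image under a chosen equivalence $\DD\otimes_\OO\CC\simeq\OO$. We use the same notation for morphisms, identifying an object with its identity map. Rigidity has the following consequences~\cite[Chapter 1, \S9]{gr}.

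\begin{enumerate}
\item[(R)] The categories $\CC$ and $\DD$ are dualizable. The spectrum $\map(1,\pair{\psi}{y})$ defines equivalences $\CC\simeq\Fun^L(\DD,\Sp)$ and $\DD\simeq\Fun^L(\CC,\Sp)$. The functor $\DD\otimes_{S^0}\CC\to\DD\otimes_\OO\CC$ has a colimit-preserving right adjoint.
\end{enumerate}

We call $L\in\CC$ a \emph{basis} if the functor $\OO\to\CC$, $M\mapsto M\otimes L$, is an equivalence. In that case $\pair{-}{L}$ is an equivalence too, so $\DD$ has a basis $L'$ with $\pair{L'}{L}\simeq1$. The next three lemmas are standard, and we include their short proofs.

\begin{lemma} \label{lem:basis}
If $\pair{L'}{L}\simeq 1$, then $L$ is a basis of $\CC$.
\end{lemma}

\begin{proof}
Regard $L$ and $L'$ as $\OO$-linear functors out of $\OO$. The equivalence $L'\otimes L:\OO\to\DD\otimes_\OO\CC$ can be written both as $(L'\otimes\CC)\circ L$ and as $(\DD\otimes L)\circ L'$. Thus $L$ has a left inverse and $\DD\otimes L$ has a right inverse. Since $\DD$ is invertible, $L$ has a right inverse as well.
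\end{proof}

\begin{lemma} \label{lem:proper}
If $g$ in $\DD$ and $h$ in $\CC$ are compact morphisms, then $g\boxtimes h$ is compact. For $\OO=\Mod_R$, the map $\pair{g}{h}$ therefore factors through a perfect module.
\end{lemma}

\begin{proof}
For large $\kappa$, the functor $\hat Y$ embeds $\CC$ in the compactly generated category $\Ind(\CC^\kappa)$, with a colimit-preserving right adjoint. The same goes for $\DD$. The tensor product of these two embeddings over $S^0$ is again fully faithful, and it takes the tensor product of $g$ and $h$ to a map factoring through a compact object. Fully faithful colimit-preserving functors reflect compactness of morphisms, so that tensor product is compact in $\DD\otimes_{S^0}\CC$. Conclude by (R) and (C1).
\end{proof}

\begin{lemma} \label{lem:fredholm}
If $k$ is a compact endomorphism of an object $z$ in a dualizable category, then the cofibre of $1-k$ is a compact object.
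\end{lemma}

\begin{proof}
Let $Q$ be the cofibre of $\hat Y\to Y$. It is an exact functor that vanishes exactly on the compact objects. The ind-object $Q(z)$ has colimit zero, so it receives no nonzero map from the image of $\hat Y$. An endomorphism of $Q(z)$ is therefore null if its composite with $Y(z)\to Q(z)$ is null. This applies to $Q(k)$, because $Y(k)$ factors through $\hat Y(z)$. Hence $Q(1-k)$ is an equivalence.
\end{proof}

\section{Connectivity in an Invertible Category} \label{sec:connectivity}

The connectivity of an $R$-module can be read off by pairing it with the single object $R$. In an invertible category we have no such test object, but we will find a test morphism that does almost as well. In this section $R$ is connective, $\CC$ is an invertible $R$-linear category, and $\DD$ is its inverse.

\subsection{The Level of a Map}

A module is $k$-connective if its homotopy groups vanish in degrees less than $k$.

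\begin{defn}
The \emph{level} $\lambda(h)\in\Z\cup\{\pm\infty\}$ of a map $h$ of $R$-modules is the supremum of the integers $k$ such that $h$ factors through a $k$-connective $R$-module.
\end{defn}

The level of an identity map is the connectivity of the module. Composing $h$ with other maps cannot lower its level. If $\lambda(h)\geq a$ and $\lambda(h')\geq b$, then $\lambda(h\otimes h')\geq a+b$. A product of maps of level at least $k$ has level at least $k$. Since perfect modules are bounded below, lemma~\ref{lem:proper} shows that
\begin{equation} \label{eq:proper}
\lambda\pair{g}{h}>-\infty\quad\text{whenever $g$ and $h$ are compact.}
\end{equation}
The behaviour of levels under extension is a form of the ghost lemma; compare~\cite{christensen}.

\begin{lemma} \label{lem:ladder}
Let $M'\to M\to M''$ be a cofibre sequence, and let $p:A\to M$ and $q:M\to B$ be maps. If the composites $A\to M''$ and $M'\to B$ have level at least $k$, then so does $qp$.
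\end{lemma}

\begin{proof}
Factor the two composites through $k$-connective modules $T''$ and $T'$, respectively. The map $p$ lifts to the pullback $U=M\times_{M''}T''$, which lies in a cofibre sequence $M'\to U\to T''$. The composite $U\to M\to B$ extends over the pushout $U\sqcup_{M'}T'$. This pushout is an extension of $T''$ by $T'$, so it is $k$-connective.
\end{proof}

\subsection{A Test Morphism}

The following proposition says that one compact morphism on each side governs the whole pairing.

\begin{prop} \label{prop:control}
There are an integer $d\geq1$, a compact morphism $f$ in $\DD$, and a compact morphism $u$ in $\CC$ with the following property. Let $g=g_d\cdots g_1$ be a composite in $\DD$, let $h=h_d\cdots h_1$ be a composite in $\CC$, and let $a,b$ be integers such that
\begin{equation} \label{eq:hyp}
\lambda\pair{g_i}{u}\geq a\quad\text{and}\quad\lambda\pair{f}{h_i}\geq b\qquad\text{for all } i.
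\end{equation}
Then $\lambda\pair{g}{h}\geq a+b$.
\end{prop}

\begin{proof}
The pairing exhibits $\DD$ as the dual of $\CC$, and the associated coevaluation $\Mod_R\to\EE:=\CC\otimes\DD$ is an equivalence. So $\EE$ is compactly generated, and the image $\Delta\in\EE$ of $R$ is compact. Pairing in both variables assigns to $W\in\EE$, $\psi\in\DD$, and $y\in\CC$ an $R$-module $W(\psi,y)$. This assignment is exact in each variable, and there are natural equivalences
\[
(x\boxtimes\phi)(\psi,y)\simeq\pair{\psi}{x}\otimes\pair{\phi}{y},\qquad
\Delta(\psi,y)\simeq\pair{\psi}{y}.
\]
Say that a morphism $w$ of $\EE$ is \emph{controlled} if there is a triple $(d,f,u)$, with $f$ and $u$ compact, for which~\eqref{eq:hyp} always implies $\lambda(w(g,h))\geq a+b$. We must show that $\id_\Delta$ is controlled. We begin with three observations.

\begin{enumerate}
\item If $u$ and $f$ are compact, then $u\boxtimes f$ is controlled by $(1,f,u)$.
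\item A composite of a controlled morphism with arbitrary morphisms is controlled. If $w$ is controlled by $(d,f,u)$, then $\Sigma^nw$ is controlled by $(d,\Sigma^nf,u)$.
\item Let $V'\to V\to V''$ be a cofibre sequence, with maps $p:A\to V$ and $q:V\to B$. Suppose that $A\to V''$ is controlled by $(d_1,f_1,u_1)$ and $V'\to B$ by $(d_2,f_2,u_2)$. Then $qp$ is controlled by $(d_1+d_2,f_1\oplus f_2,u_1\oplus u_2)$.
\end{enumerate}
The first two are immediate. For the third, write $g=g''g'$ and $h=h''h'$, where $g'$ and $h'$ consist of the first $d_1$ factors. Then $(qp)(g,h)=q(g'',h'')\circ p(g',h')$, and lemma~\ref{lem:ladder} applies.

Call $W\in\EE$ \emph{good} if every map $A\to W$ from a compact object factors as $A\to A'\to W$, with $A'$ compact and $A\to A'$ controlled. The zero object is good, and good objects are closed under shifts and filtered colimits.

We check that they are closed under extensions. Let $W'\to W\to W''$ be a cofibre sequence with $W'$ and $W''$ good, and let $A\to W$ be a map from a compact object. Factor $A\to W''$ as a controlled map $A\to A''$ to a compact object, followed by a map $A''\to W''$. Then $A\to W$ lifts to the pullback $U=W\times_{W''}A''$, which is the cofibre of a map $\Sigma^{-1}A''\to W'$. For any object $B$ under $\Sigma^{-1}A''$, let $U_B$ be the cofibre of $\Sigma^{-1}A''\to B$. The object $W'$ is a filtered colimit of compact objects $B$ under $\Sigma^{-1}A''$, so $A\to U$ lifts to $U_B$ for one of them. Factor $B\to W'$ as $B\to B'\to W'$, with $B'$ compact and $B\to B'$ controlled. We obtain a factorization
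\[
A\longrightarrow U_B\longrightarrow U_{B'}\longrightarrow W
\]
of the given map, and $U_{B'}$ is compact. Observation (3), applied to the cofibre sequence $B\to U_B\to A''$, shows that $A\to U_{B'}$ is controlled. So $W$ is good, and the good objects form a localizing subcategory.

Next, each $x\boxtimes\phi$ is good. By (C2) and (C3), a map to it from a compact object factors through a composite $(u'\boxtimes f')\circ(u\boxtimes f)$ in which $u,u',f,f'$ are all compact. Here $u\boxtimes f$ is controlled, and $u'\boxtimes f'$ factors through a compact object by lemma~\ref{lem:proper}.

The objects $x\boxtimes\phi$ generate $\EE$ under colimits, so $\Delta$ is good. As $\Delta$ is compact, its identity map is controlled.
\end{proof}

Fix $d$, $f$, and $u$ as in the proposition.

\begin{defn}
The \emph{connectivity} of $y\in\CC$ is $\nu(y)=\lambda\pair{f}{y}$, and that of $\psi\in\DD$ is $\nu(\psi)=\lambda\pair{\psi}{u}$.
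\end{defn}

Clearly $\nu(\Sigma y)=\nu(y)+1$, and $\nu(M\otimes y)\geq k+\nu(y)$ if $M$ is $k$-connective. Taking all the $g_i$ and $h_i$ to be identity maps in the proposition gives
\begin{equation} \label{eq:pairing}
\nu(\psi)\geq a\ \text{ and }\ \nu(y)\geq b\quad\Longrightarrow\quad\pair{\psi}{y}\text{ is $(a+b)$-connective.}
\end{equation}
The setup is symmetric in $\CC$ and $\DD$, so the remaining results of this section hold for both.

\begin{prop} \label{prop:quasi}
There is an integer $c\geq0$ such that:
\begin{enumerate}
\item[(i)] $\nu(y)\geq\min(\nu(y'),\nu(y''))-c$ for every cofibre sequence $y'\to y\to y''$;
\item[(ii)] $\nu(\prod_ny_n)\geq\inf_n\nu(y_n)-c$ for every family of objects $y_n$.
\end{enumerate}
\end{prop}

The functors $\pair{\psi}{-}$ need not preserve products, so for (ii) we require a lemma.

\begin{lemma} \label{lem:products}
Let $y=\prod_ny_n$, and let $F(\psi)$ be the fibre of $\pair{\psi}{y}\to\prod_n\pair{\psi}{y_n}$. Then $F:\DD\to\Mod_R$ takes compact morphisms to null maps.
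\end{lemma}

\begin{proof}
Let $F^c$ be the composite of $\hat Y$ with the extension of $F$ to ind-objects. Thus $F^c(\psi)=\colim F(\psi_i)$, where $(\psi_i)$ represents $\hat Y(\psi)$. The functor $F^c$ preserves colimits, and there is a natural map $\epsilon:F^c\to F$. If $g:\psi\to\psi'$ is compact, then $F(g)$ factors through $\epsilon_{\psi'}$. It is therefore enough to prove that $F^c=0$.

Pass to underlying spectra. By (R), we have $F^c\simeq\pair{-}{z}$ for some $z\in\CC$. Again by (R), the spectrum of natural transformations from $\pair{-}{z}$ to $F$ is the fibre of $\map(z,y)\to\prod_n\map(z,y_n)$, which is zero. Hence $\epsilon$ vanishes on homotopy groups, and so does $F(g)$ for every compact $g$. By (C2), it follows that $\pi_*F^c(\psi)=\colim\pi_*F(\psi_i)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
Let $g$ be any compact morphism of $\DD$. By (C3) it is a composite of $d$ compact morphisms $g_i$, and by~\eqref{eq:proper} there is an integer $c_g$ with $\lambda\pair{g_i}{u}\geq-c_g$ for all $i$. Proposition~\ref{prop:control}, with each $h_i=\id_y$, gives
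\[
\lambda\pair{g}{y}\geq\nu(y)-c_g\qquad\text{for all }y\in\CC.
\]
Now factor $f$ as $\phi_0\xrightarrow{g'}\psi\xrightarrow{g''}\phi_1$ with $g'$ and $g''$ compact, and put $c=\max(c_{g'},c_{g''},0)$.

For (i), apply lemma~\ref{lem:ladder} to the cofibre sequence $\pair{\psi}{y'}\to\pair{\psi}{y}\to\pair{\psi}{y''}$ and the maps $p=\pair{g'}{y}$ and $q=\pair{g''}{y}$. The two composites in that lemma factor through $\pair{g'}{y''}$ and $\pair{g''}{y'}$.

For (ii), let $y=\prod_n y_n$, and use the same $p$ and $q$ with the cofibre sequence $F(\psi)\to\pair{\psi}{y}\to\prod_n\pair{\psi}{y_n}$. The first composite factors through $\prod_n\pair{g'}{y_n}$. The second factors through $F(g'')$, which is null by lemma~\ref{lem:products}.
\end{proof}

\subsection{Convergence of Towers}

Part (i) of proposition~\ref{prop:quasi} makes $2^{-\nu}$ resemble a quasi-norm. The dyadic grouping in the next proof is borrowed from the theory of quasi-normed spaces, where it underlies the Aoki--Rolewicz theorem~\cite{kpr}.

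\begin{prop} \label{prop:tower}
Let $y$ be the limit of a tower $\cdots\to y_1\to y_0$ in $\CC$. Suppose there is a constant $c_0$ with $\nu(\fib(y_n\to y_{n-1}))\geq n-c_0$ for all $n\geq1$. Then there is a constant $c_1$ with $\nu(\fib(y\to y_n))\geq n-c_1$ for all $n\geq0$.
\end{prop}

\begin{proof}
For $a\leq b$ put $F_{a,b}=\fib(y_b\to y_a)$. For $a\leq m\leq b$ there is a cofibre sequence $F_{m,b}\to F_{a,b}\to F_{a,m}$. Choosing $m$ halfway between $a$ and $b$, and inducting on $j$ with proposition~\ref{prop:quasi}(i), we find that
\[
\nu(F_{a,b})\geq a-c_0-jc\qquad\text{whenever } b-a\leq2^j.
\]
Now fix $m\geq n$. Put $a_j=n+2^j-1$, and let $J$ be the largest index with $a_J\leq m$. For $0\leq j\leq J$, the object $G_j=F_{a_j,\min(a_{j+1},m)}$ satisfies $\nu(G_j)\geq a_j-c_0-jc$. We have $F_{a_J,m}=G_J$, and for $j<J$ there is a cofibre sequence $F_{a_{j+1},m}\to F_{a_j,m}\to G_j$. In assembling $F_{n,m}$ from these sequences, $G_j$ passes through at most $j+1$ extensions. Hence
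\[
\nu(F_{n,m})\ \geq\ \min_{0\leq j\leq J}\bigl(\nu(G_j)-(j+1)c\bigr)\ \geq\ n-c_0+\min_{j\geq0}\bigl(2^j-1-(2j+1)c\bigr).
\]
The last minimum is finite and does not depend on $n$ or $m$.

Finally, $\fib(y\to y_n)=\lim_mF_{n,m}$ is an extension of $\prod_mF_{n,m}$ by $\Sigma^{-1}\prod_mF_{n,m}$. Applying both parts of proposition~\ref{prop:quasi} lowers the bound by at most a further $2c+1$.
\end{proof}

\section{Connective Coefficients} \label{sec:connective}

Over a complete local ring, one trivializes a line bundle modulo each power of the maximal ideal and then takes a limit. We now do the same along the Postnikov tower of a connective ring spectrum, using section~\ref{sec:connectivity} to show that the limit has the expected reduction.

Put $R_n=\tau_{\leq n}R$. For an $R$-linear category $\CC$, write $\CC_n=\CC\otimes\Mod_{R_n}$. This is the category of $R_n$-modules in $\CC$, and we use the same symbol for an object of $\CC_n$ and its underlying object of $\CC$. We write $\pair{-}{-}_0$ for the $R_0$-linear pairing of $\DD_0$ with $\CC_0$.

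\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\CC$ be invertible. By theorem~\ref{thm:stefanich}, $\CC_0$ is compactly generated. By theorem~\ref{thm:ag}, it is the base change of a compactly generated invertible $R$-linear category $\mathcal{B}$. Replacing $\CC$ by $\CC\otimes\mathcal{B}^{-1}$, we may assume that $\CC_0$ has a basis $L_0$. It now suffices to show that $\CC$ has a basis. Let $\DD$ be the inverse of $\CC$, and let $L_0'$ be a basis of $\DD_0$ with $\pair{L_0'}{L_0}_0\simeq R_0$.

\emph{Step 1: A tower of bases.} Each $\CC_n$ is compactly generated by theorem~\ref{thm:stefanich}. It has a basis, because $\pi_0\Br(R_n)\to\pi_0\Br(R_0)$ is injective. Any two bases differ by an invertible module, and $\pi_0\Pic(R_n)\to\pi_0\Pic(R_{n-1})$ is surjective. We can therefore choose bases $L_n\in\CC_n$ inductively, together with equivalences $R_{n-1}\otimes_{R_n}L_n\simeq L_{n-1}$. These form a tower in $\CC$ with layers
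\[
\fib(L_n\to L_{n-1})\simeq\Sigma^n\pi_nR\otimes_{R_n}L_n\simeq\Sigma^n\pi_nR\otimes_{R_0}L_0 .
\]
Let $L\in\CC$ be its limit. Construct $L'\in\DD$ from $L_0'$ in the same way.

\emph{Step 2: The tower converges.} The functor $\pair{-}{L_0}:\DD\to\Mod_{R_0}$ is the base change $\DD\to\DD_0$ followed by an equivalence. By (C1) it preserves compact morphisms. So $\pair{f}{L_0}$ factors, as a map of $R_0$-modules, through a perfect $R_0$-module. Suppose this module is $(-c_0)$-connective. For every $k$-connective $R_0$-module $M$ we then have
\[
\nu(M\otimes_{R_0}L_0)=\lambda\bigl(M\otimes_{R_0}\pair{f}{L_0}\bigr)\geq k-c_0 .
\]
Thus $\nu(L_0)>-\infty$, and proposition~\ref{prop:tower} applies to give
\begin{equation} \label{eq:converge}
\nu(\fib(L\to L_n))\geq n-c_1\qquad\text{for all }n\geq0.
\end{equation}
Taking $n=0$ and using proposition~\ref{prop:quasi}(i), we see that $\nu(L)>-\infty$. By symmetry, $\nu(L_0')>-\infty$ and $\nu(L')>-\infty$.

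\emph{Step 3: The reduction of $L$ is $L_0$.} Let $G_n\in\CC_n$ be the fibre of the map $R_n\otimes L\to L_n$ adjoint to $L\to L_n$. Then $R_0\otimes_{R_n}G_n\simeq G_0$. The factorization $L\to R_n\otimes L\to L_n$ gives a cofibre sequence
\[
\tau_{>n}R\otimes L\longrightarrow\fib(L\to L_n)\longrightarrow G_n .
\]
By~\eqref{eq:converge} and proposition~\ref{prop:quasi}(i), we have $\nu(G_n)\geq n-c_2$ for a constant $c_2$. By~\eqref{eq:pairing}, the $R_n$-module $\pair{L_0'}{G_n}$ is then $(n-c_3)$-connective for a constant $c_3$. The same is true of
\[
\pair{L_0'}{G_0}\simeq R_0\otimes_{R_n}\pair{L_0'}{G_n}.
\]
Since $n$ is arbitrary, $\pair{L_0'}{G_0}=0$. But $\pair{L_0'}{G_0}\simeq\pair{L_0'}{R_0\otimes G_0}_0$, and $L_0'$ is a basis, so $R_0\otimes G_0=0$. Being an $R_0$-module, $G_0$ is a retract in $\CC$ of $R_0\otimes G_0$, and so it vanishes. Hence $R_0\otimes L\simeq L_0$. By symmetry, $R_0\otimes L'\simeq L_0'$.

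\emph{Step 4: $L$ is a basis.} The $R$-module $M=\pair{L'}{L}$ is bounded below, by step 2 and~\eqref{eq:pairing}. By step 3, $R_0\otimes M\simeq\pair{L_0'}{L_0}_0\simeq R_0$. The lowest nonzero homotopy group of a bounded below module is unchanged by tensoring with $R_0$. So $M$ is connective and $\pi_0M\cong R_0$. A generator of $\pi_0M$ gives a map $R\to M$ whose cofibre is bounded below and is killed by $R_0\otimes-$, and hence is zero. Thus $\pair{L'}{L}\simeq R$, and lemma~\ref{lem:basis} completes the proof.
\end{proof}

\begin{remark}
Section~\ref{sec:connectivity} uses both the compactness of the diagonal $\Delta$ and the fact that the pairing preserves compact morphisms. These are the conditions of smoothness and properness. Smoothness alone does not force a dualizable category to be compactly generated, by an example of Frolov~\cite{frolov}.
\end{remark}

\section{Periodic Coefficients} \label{sec:periodic}

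A periodic ring spectrum has no Postnikov tower to climb. If it is even regular, however, it has residue fields that are locally perfect as modules. These need not be commutative ring spectra, so we cannot base change to them and appeal to the known result for fields. We instead use them to reduce the existence of a compact object to linear algebra.

\subsection{The Local Case}

Let $\CC$ be an invertible $R$-linear category with inverse $\DD$. The formulas $\pair{\phi}{x}\otimes y$ and $\pair{\phi}{y}\otimes x$ define two equivalences $\DD\otimes\CC\otimes\CC\to\CC$. They differ by an $R$-linear autoequivalence of $\CC$, and $\Fun^L_R(\CC,\CC)\simeq\Mod_R$. So there are an invertible module $N$ and a natural equivalence
\begin{equation} \label{eq:swap}
\pair{\phi}{x}\otimes y\simeq N\otimes\pair{\phi}{y}\otimes x .
\end{equation}

Assume that $R$ is even regular. For a homogeneous ideal $I=(t_1,\dots,t_n)$ of $\pi_*R$, let $\Mod_R^I$ be the category of modules with $I$-power torsion homotopy. It is generated by the perfect module $R/t_1\otimes\cdots\otimes R/t_n$. The category $\CC^I=\CC\otimes\Mod_R^I$ is dualizable, and it embeds in $\CC$ with a colimit-preserving right adjoint. Its image is the localizing subcategory generated by the objects $R/t_1\otimes\cdots\otimes R/t_n\otimes y$.

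\begin{prop} \label{prop:local}
If $R$ is even regular and $\pi_*R$ has a unique maximal homogeneous ideal $\mm$, then $\CC^\mm$ has a compact generator.
\end{prop}

\begin{proof}
Let $\kappa$ be the quotient of $R$ by a regular sequence generating $\mm$. This is a perfect module, and $\kappa_*=\pi_*R/\mm$ is a graded field. Since $R$ is even, $\kappa$ admits an associative unital product over $R$~\cite{strickland,angeltveit}. For any $R$-module $M$, choosing a basis of $\pi_*(\kappa\otimes M)$ shows that $\kappa\otimes M$ is a sum of shifts of $\kappa$. The sum is finite if $M$ is perfect.

\emph{Step 1: A self-referential morphism.} The modules $\pair{\phi}{x}$ generate $\Mod_R$, so $\kappa\otimes\pair{\phi}{x}\neq0$ for some $\phi$ and $x$. After shifting $x$, we may assume that this module has $\kappa$ as a retract. As $\kappa$ is compact, (C2) provides compact morphisms $g:\phi_0\to\phi$ and $h:x_0\to x$ such that $\id_\kappa$ factors through $\kappa\otimes\pair{g}{h}$. Put $z=\kappa\otimes x$ and $v=\kappa\otimes h:\kappa\otimes x_0\to z$.

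Write $h=h''h'$ with $h'$ and $h''$ compact. The morphism $\kappa\otimes h'$ factors through
\[
\kappa\otimes\pair{g}{h}\otimes h'\ \simeq\ \kappa\otimes N\otimes\pair{g}{h'}\otimes h,
\]
where we have used~\eqref{eq:swap}. By lemma~\ref{lem:proper}, $\pair{g}{h'}$ factors through a perfect module $P$. So $\kappa\otimes h'$ factors through $\kappa\otimes N\otimes P\otimes h$, which is a finite direct sum of shifts of $v$. Composing with the compact morphism $\kappa\otimes h''$, we obtain
\begin{equation} \label{eq:selfref}
v=\sum_{i=1}^r e_i\,v\,b_i ,
\end{equation}
where the $b_i$ are graded endomorphisms of $\kappa\otimes x_0$ and the $e_i$ are \emph{compact} graded endomorphisms of $z$.

\emph{Step 2: A compact object.} The $e_i$ act on the graded $\kappa_*$-module $\pi_*\pair{\phi}{z}$. Let $V$ be the sum of the images of the maps $\pi_*\pair{g}{e_i}$. By lemma~\ref{lem:proper} and the Noetherian hypothesis, $V$ has finite rank. It is stable under each $e_j$, because the image of $\pi_*\pair{g}{e_je_i}$ lies in that of $\pi_*\pair{g}{e_j}$.

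Let $W$ be the image of $\pi_*\pair{g}{v}$. It is nonzero, since $\id_\kappa$ factors through $\pair{g}{v}$. Equation~\eqref{eq:selfref} shows that $W\subset V$ and $W\subset\sum_ie_iW$. So there are arbitrarily long words in the $e_i$ that act nontrivially on $V$. Levitzki's theorem~\cite[\S2.1]{rr} says that in a semigroup of nilpotent $m\times m$ matrices over a field, every product of $m$ elements is zero. Applying it over the fraction field of $\kappa_*$, we find a nonempty word $e$ that does not act nilpotently on $V$. Replacing $e$ by its square, we may take its degree to be even.

The operator $e$ is invertible on the nonzero graded subspace $V_1=e^mV$ for $m$ large. By the Cayley--Hamilton theorem, there is a polynomial $q$ with homogeneous coefficients in $\pi_*R$ such that $k=e\,q(e)$ has degree zero and acts as the identity on $V_1$. Then $k$ is a compact endomorphism of $z$, and $1-k$ is not an equivalence. By lemma~\ref{lem:fredholm}, the cofibre $t$ of $1-k$ is a nonzero compact object, and it lies in $\CC^\mm$.

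\emph{Step 3: The object $t$ generates.} Choose $\psi$ with $\pair{\psi}{t}\neq0$. This module is $\mm$-power torsion, so $\kappa\otimes\pair{\psi}{t}$ is a nonzero sum of shifts of $\kappa$. For every $y\in\CC$, some shift of $\kappa\otimes y$ is therefore a retract of
\[
\kappa\otimes\pair{\psi}{t}\otimes y\ \simeq\ \kappa\otimes N\otimes\pair{\psi}{y}\otimes t .
\]
The right side lies in the localizing subcategory generated by $t$, and the objects $\kappa\otimes y$ generate $\CC^\mm$.
\end{proof}

\subsection{Gluing}

The passage from local to global uses (C4), as in Stefanich's proof of theorem~\ref{thm:stefanich}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that $\CC$ is not compactly generated. Choose a homogeneous ideal $I$ that is maximal among those for which $\CC^I$ is not compactly generated; it is a proper ideal. If $a$ and $b$ are homogeneous elements with $ab\in I$, then $\CC^I$ is generated by $\CC^{I+(a)}$ and $\CC^{I+(b)}$. So $I$ is a prime ideal $\pp$.

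Let $\mathcal{A}\subset\CC^\pp$ be the localizing subcategory generated by the categories $\CC^{\pp+(s)}$, for homogeneous $s\notin\pp$. By the maximality of $\pp$, it is generated by compact objects of $\CC^\pp$. The quotient $\CC^\pp/\mathcal{A}$ is obtained by inverting all such $s$, so it is the $\pp$-power torsion subcategory of the invertible $R_\pp$-linear category $\CC\otimes\Mod_{R_\pp}$. This is compactly generated by proposition~\ref{prop:local}. By (C4), $\CC^\pp$ is compactly generated, which is a contradiction.
\end{proof}

\begin{example}
The conclusion of theorem~\ref{thm:main} also holds for $KO$. Indeed, $K\simeq KO\wedge C\eta$ is a perfect $KO$-module, and $K\otimes_{KO}-$ is conservative on $\Mod_{KO}$. It is then also conservative on any invertible $KO$-linear category $\CC$, as one sees by pairing with objects of the inverse. The forgetful functor $\Mod_K(\CC)\to\CC$ thus has a conservative, colimit-preserving right adjoint, given by tensoring with the dual of $K$. So it carries compact generators to compact generators.
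\end{example}

\begin{remark}
The natural completion of theorem~\ref{thm:main} would be the equality $\Brbig(R)=\Br(R)$ for every commutative ring spectrum $R$. We have neither a proof nor a counterexample. Section~\ref{sec:connectivity} needs perfect modules to be bounded below, and proposition~\ref{prop:local} needs a perfect residue field. Neither argument applies as it stands to a ring such as the $T(n)$-local sphere.
\end{remark}

\section{Modules over Sheaves of Spectra} \label{sec:sheaves}

Corollary~\ref{cor:haunts} concerns local systems, so local constancy is built into its hypotheses. We close by showing that this too is a consequence of invertibility, if we take as structure stack the category $\Shv(X)$ of all sheaves of spectra on $X$. The result is the exact counterpart of the fact that invertible sheaves on a scheme are locally free of rank one.

\begin{theorem}
Let $X$ be a locally compact Hausdorff space, and let $\CC$ be an invertible $\Shv(X)$-module in presentable categories. Then each point of $X$ has an open neighbourhood $U$ such that $\CC\otimes_{\Shv(X)}\Shv(U)\simeq\Shv(U)$ as $\Shv(U)$-modules.
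\end{theorem}

\begin{proof}
Fix $p\in X$. Restricting to a compact neighbourhood, we may assume that $X$ is compact. Then $\Shv(Z)$ is rigid for every closed $Z\subset X$~\cite{knp}. It is the category of modules over the idempotent algebra $S_Z\in\Shv(X)$ given by the constant sheaf on $Z$. Write $\CC_Z=\Mod_{S_Z}(\CC)$ and $y_Z=S_Z\otimes y$. As $Z$ runs over the closed neighbourhoods of $p$ we have $S_p=\colim S_Z$, and hence $y_p=\colim y_Z$. In particular, if $P$ is compact in some $\CC_{Z_0}$, then
\begin{equation} \label{eq:stalk}
\map(P_p,y_p)\simeq\colim_{Z\subset Z_0}\map(P_Z,y_Z).
\end{equation}

By corollary~\ref{cor:sphere}, the stalk $\CC_p$ has a basis $L$. We claim that $L$ is the stalk of a compact object of some $\CC_Z$. Regard $L$ as an object of $\CC$, and write it as a colimit as in (C2). Since $L$ is compact in $\CC_p$, there is a compact morphism $r:y\to L$ in $\CC$ whose stalk has a section $s:L\to y_p$. Factor $r$ as a composite $y\to y'\to L$ of compact morphisms. The map $y'\to L\to y_p$ lifts to some $y_Z$. This yields a compact endomorphism $k$ of $y_Z$ in $\CC_Z$ whose stalk is the idempotent $s\,r_p$. By lemma~\ref{lem:fredholm}, the cofibre $P$ of $1-k$ is compact in $\CC_Z$, and its stalk is $L\oplus\Sigma L$. By~\eqref{eq:stalk}, after shrinking $Z$ the projection onto $L$ lifts to an idempotent in $\pi_0\End(P)$. Its image is the required compact object $\widetilde L$.

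In the same way, lift the dual basis $L'$ to a compact object $\widetilde L'$ of the inverse of $\CC_Z$, shrinking $Z$ if necessary. By lemma~\ref{lem:proper}, the sheaf $\pair{\widetilde L'}{\widetilde L}$ is compact in $\Shv(Z)$. So is the unit, and the two have equivalent stalks at $p$. By~\eqref{eq:stalk}, applied to $\Shv(Z)$, they become equivalent on a smaller closed neighbourhood. There $\widetilde L$ is a basis by lemma~\ref{lem:basis}, and we take $U$ to be the interior of that neighbourhood.
\end{proof}

\end{document}
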